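\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\providecommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\def\p{\partial}
\def\ls{\lesssim}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}

\title{Strange Attractors for the Navier--Stokes Inflow Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unforced 2D Navier--Stokes system with time-independent boundary data can have strange attractors. The normal velocity and the vorticity are prescribed on the boundary of any smooth planar domain with enough holes. For every small viscosity, suitable data near those of a uniform flow produce an attracting invariant manifold whose dynamics is $C^1$-close to a given finite-dimensional flow. The size of the basin is bounded below independently of the viscosity.
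\end{abstract}

\maketitle

\section{Introduction}

The model equation
\[
\p_tf+\p_xf-\nu\p_x^2f=0
\]
is solved by $e^{\alpha x-\alpha(1-\nu\alpha)t}$. On a bounded interval $e^{\alpha x}$ is comparable to $1$, so comparison with this solution gives exponential decay at a rate which survives as $\nu\to0$. Guo and Wang \cite{GW} used this exponential weight, at $\nu=0$, to turn an inflow boundary condition into interior dissipation. Applying it to the vorticity, they proved the stability of a class of shear flows of the 3D Euler system in a finite pipe.

We construct chaotic flows, and use the same weight in some of our estimates. The weight damps the vorticity, but in a domain with holes it does not act on the circulations around the holes. If the boundary vorticity is small, these circulations move slowly and the vorticity is slaved to them. Our main observation is that their motion can be prescribed. A vorticity profile $b$ which leaves an inflow wall with slope $\xi$ carries, in suitable coordinates, the flux
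\begin{equation}\label{toy}
\int b+\nu\int\xi\, b'-\nu^2\int\xi^2\,b''+O(\nu^3).
\end{equation}
The slope is an affine function of the circulations, and the flux is their rate of change. Thus the fixed function $b$ encodes a quadratic differential equation.

\subsection{2D Navier--Stokes System}

Let $\Omega\subset\R^2$ be a bounded connected open set with $C^\infty$ boundary and outward normal $n$. We write $\gamma_0$ for the outer component of $\p\Omega$ and $\gamma_1,\dots,\gamma_N$ for the boundaries of the $N$ holes. We study
\begin{equation}\label{NS}
\begin{cases}
\p_tu+u\cdot\nabla u+\nabla p=\nu\Delta u&\text{in }\Omega,\\
\dive u=0&\text{in }\Omega.
\end{cases}
\end{equation}

$\bullet$ \textit{Boundary Data.} We impose
\begin{equation}\label{BC}
u\cdot n=g,\qquad \curl u=\omega_b\qquad\text{on }\p\Omega,
\end{equation}
where $g,\omega_b\in C^\infty(\p\Omega)$ do not depend on time and $\int_{\p\Omega}g=0$. This is the viscous form of the inflow condition of \cite{Y64,GW}. For $g=\omega_b=0$ it is the free boundary condition of \cite{L}. The uniform flow $e_1=(1,0)$ has the data $(e_1\cdot n,0)$. Problem \eqref{NS}--\eqref{BC} generates a global semiflow $S(t)$ on
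\[
\mathcal X=\{u\in H^2(\Omega;\R^2):\ \dive u=0,\ u\text{ satisfies \eqref{BC}}\}.
\]

Our first result says that every finite-dimensional dynamics is approximated by $S(t)$.

\begin{theorem}\label{main}
Let $D\subset\R^m$ be a compact domain with smooth boundary, let $X$ be a $C^1$ vector field on $D$ pointing strictly inward on $\p D$, and let $\delta>0$. There is $N_0$ such that the following holds for every $\Omega$ with $N\ge N_0$ holes.

There exist $g$, which may be taken arbitrarily $C^\infty$-close to $e_1\cdot n$, a smooth field $u_*$ with $\dive u_*=\curl u_*=0$ and $u_*\cdot n=g$, and constants $\nu_0,\delta_0>0$. For each $0<\nu\le\nu_0$ there exist $b\in C^\infty(\p\Omega)$, supported in $\{g<0\}$, and $\eps_0>0$ such that, for $\omega_b=\eps b$ with $0<\eps\le\eps_0$:

(1) There are a $C^1$ embedding $\Psi:D\to\mathcal X$ and an inward pointing $C^1$ field $\tilde X$ on $D$, with flow $\varphi^t$, such that
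\[
\|\tilde X-X\|_{C^1(D)}\le\delta,\qquad S(t)\Psi(y)=\Psi(\varphi^{\eps t}(y))\quad(y\in D,\ t\ge0).
\]
Moreover, $\norm{\Psi(y)-\Psi(y')}_{L^2}\ge\delta_0|y-y'|$.

(2) There are an open neighborhood $\mathcal U\subset\mathcal X$ of $\Psi(\operatorname{int}D)$ and constants $C,c>0$, depending on $\nu$ and $\eps$, such that
\[
\dist_{H^2}(S(t)u,\Psi(D))\le Ce^{-ct}\qquad(t\ge1)
\]
for all $u\in\mathcal U$ and for all $u$ in
\[
\mathcal V=\{u\in\mathcal X:\ \norm{u-u_*}_{L^2}+\norm{\curl u}_{L^\infty}\le\delta_0\}.
\]
\end{theorem}

Note that $g$, $u_*$ and $\delta_0$ do not depend on $\nu$. For the Lorenz system \cite{Lo} on a trapping ellipsoid, the proof gives $N_0=5$ for every $\delta$.

\subsection{Strange Attractors}

Our second result follows by choosing a structurally stable $X$.

\begin{theorem}\label{strange}
There is $N_1$ with the following property. For every $\Omega$ with at least $N_1$ holes and every sufficiently small $\nu>0$, there are smooth time-independent data \eqref{BC} for which $S(t)$ has a compact invariant set $\mathcal A\subset\mathcal X$ such that:

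(1) $\mathcal A$ uniformly attracts a neighborhood of itself, as well as the set $\mathcal V$;

(2) $\mathcal A$ is a hyperbolic attractor of the flow on a finite-dimensional $C^1$ invariant manifold, and is orbit equivalent to the suspension of the Smale--Williams solenoid.

In particular, the flow on $\mathcal A$ is transitive, has dense periodic orbits and has positive topological entropy. The $L^2$ diameter of $\mathcal A$ is bounded below independently of $\nu$.
\end{theorem}

The solenoid may be replaced by any hyperbolic attractor of a smooth flow. By the scaling $u\mapsto\lambda u(\lambda t,x)$, $\nu\mapsto\lambda\nu$, strange attractors occur at every viscosity for suitable data.

Ruelle and Takens \cite{RT} proposed that the irregular motion of a steadily driven viscous fluid takes place on a strange attractor. Proving that such attractors exist in hydrodynamics is on Yudovich's list of open problems \cite{Y03}. The theory of global attractors \cite{T} estimates their dimension, but does not decide whether the motion on them is chaotic. We know of no earlier proof of a strange attractor for the Navier--Stokes system with time-independent data.

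The closest work is that of Vakulenko \cite{V}, who obtained strange attractors for an Oberbeck--Boussinesq model, in which the fluid is coupled to a temperature field. Like him, we follow the strategy of realizing vector fields on invariant manifolds, due to Pol\'a\v cik \cite{P}, and pass through quadratic systems. Building on Tao \cite{Ta}, Torres de Lizaur \cite{TL} embedded chaotic dynamics in the Euler equations on manifolds of high dimension. For the Navier--Stokes system, Lagrangian chaos is known under random forcing \cite{BBP}, and particle paths can simulate Turing machines under eventually stationary forcing \cite{O}. These two results concern the motion of particles, while ours concerns the evolution of the velocity field. Computer-assisted proofs have given periodic Navier--Stokes orbits \cite{BBLV} and chaos for the Kuramoto--Sivashinsky equation \cite{WZ}. That the washing out of vorticity acts as a dissipation was already stressed by Morgulis and Yudovich \cite{MY}.

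The boundary condition \eqref{BC} and the holes are essential to our proof, since they provide the neutral modes. We do not treat the no-slip or the periodic problem. Our attractors are local, and the motion on them is slow, with time scale $1/\eps$.

Section 2 separates the vorticity from the circulations. Section 3 proves \eqref{toy} and shows which slow equations can be produced. Section 4 constructs the invariant manifolds. The weight controls the remainder in \eqref{toy}, contracts the vorticity, and gives the basin $\mathcal V$. Constants implied by $\ls$ never depend on $\eps$, and in Sections 2 and 3 they do not depend on $\nu$.

\section{Vorticity and Circulations}

\subsection{Dissipation for Linear Transport-Diffusion}

The following is the viscous version of the weighted estimate of \cite{GW}.

\begin{lemma}\label{weight}
Let $0<\nu\le1/16$, and let $u$ be bounded with $u_1\ge1/2$ on $[0,T]\times\Omega$. Suppose that, with $M_0,M_1,M_2\ge0$,
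\[
\p_tf+u\cdot\nabla f-\nu\Delta f\le M_1,\qquad f|_{t=0}\le M_0,\qquad f|_{\p\Omega}\le M_2.
\]
Then, with $C_\Omega=e^{4\operatorname{diam}\Omega}$,
\[
f(t,x)\le C_\Omega(M_0e^{-t}+M_1)+M_2 .
\]
If $u$ and $f$ are independent of time, then $f\le C_\Omega M_1+M_2$.
\end{lemma}

\begin{proof}
Let $\mathsf e=\exp(4(x_1-\min_{\bar\Omega}x_1))$, so that $1\le\mathsf e\le C_\Omega$. We have
\[
(u\cdot\nabla-\nu\Delta)\mathsf e=4(u_1-4\nu)\mathsf e\ge\mathsf e .
\]
Hence $(M_0e^{-t}+M_1)\mathsf e+M_2$ is a supersolution, and the maximum principle applies. In the stationary case let $t\to\infty$.
\end{proof}

\subsection{Div--Curl Decomposition}

Write $v^\perp=(-v_2,v_1)$ and $\nabla^\perp=(-\p_2,\p_1)$. For $1\le j\le N$, let $h_j$ be harmonic, equal to $1$ on $\gamma_j$ and to $0$ on the rest of $\p\Omega$. Let $h^1,\dots,h^N$ be the basis of their span with $\int_\Omega\nabla h^k\cdot\nabla h_j=\delta_{jk}$. Let $\theta$ be harmonic with $\p_n\theta=g$, and set
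\[
u_a=\nabla\theta+\sum_{k=1}^Na_k\nabla^\perp h^k\quad(a\in\R^N),\qquad K[\omega]=\nabla^\perp\Delta_D^{-1}\omega,
\]
where $\Delta_D$ is the Dirichlet Laplacian. If $u\in\mathcal X$, then $u-\nabla\theta$ has a stream function which is constant on each $\gamma_j$. Therefore
\begin{equation}\label{decomp}
u=u_a+K[\omega],\qquad\omega=\curl u,\qquad a_j=\int_\Omega u\cdot\nabla^\perp h_j .
\end{equation}
When $\omega=0$, the vector $a$ lists the circulations around the holes. Elliptic regularity gives $\norm{K[\omega]}_{H^2}\ls\norm{\omega}_{H^1}$ and $\norm{K[\omega]}_{L^\infty}\ls\norm{\omega}_{L^\infty}$.

The momentum equation says that $\p_tu+\omega u^\perp-\nu\nabla^\perp\omega$ is a gradient. Equivalently, this field is orthogonal to $\nabla^\perp\psi$ for all $\psi\in H^1_0$ and for $\psi=h_1,\dots,h_N$. So \eqref{NS}--\eqref{BC} is equivalent to \eqref{decomp} together with
\begin{align}
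&\p_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad\omega|_{\p\Omega}=\omega_b,\label{vort}\\
&\dot a_j=\int_\Omega(\nu\nabla\omega-\omega u)\cdot\nabla h_j=\nu\int_{\p\Omega}\omega_b\,\p_nh_j-\int_\Omega\omega\,u\cdot\nabla h_j.\label{circ}
\end{align}
After subtracting a smooth extension of $\omega_b$, this is a semilinear parabolic system with a polynomial nonlinearity $\R^N\times H^1_0\to\R^N\times L^2$. It has unique local solutions, which depend smoothly on data and parameters \cite[Chapter 3]{H}. The maximum principle bounds $\omega$ for positive times, and then \eqref{circ} gives $|\dot a|\le C(1+|a|)$. Hence solutions are global.

For $b\in C^\infty(\p\Omega)$, let $w_a$ be the solution of
\begin{equation}\label{steady}
u_a\cdot\nabla w_a=\nu\Delta w_a\ \text{ in }\Omega,\qquad w_a=b\ \text{ on }\p\Omega.
\end{equation}
Since $\dive u_a=0$, this problem is coercive, and $w_a$ is smooth in $(a,x)$. We define the \emph{slow field} by
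\begin{equation}\label{slow}
F^\nu_j[b](a)=\int_\Omega(\nu\nabla w_a-w_au_a)\cdot\nabla h_j,\qquad1\le j\le N.
\end{equation}
It is linear in $b$ and nonlinear in $a$. In Section 4 we show that for $\omega_b=\eps b$ the circulations follow $\dot a\approx\eps F^\nu[b](a)$.

\section{The Slow Field}

\subsection{Stream Tubes}

Let $E_1,\dots,E_N$ be the standard basis of $\R^N$, and put $E_0=0$.

\begin{lemma}\label{tubes}
There are constants $\delta_1,c_1>0$ and, for $1\le j\le N$, an index $k(j)\in\{0,\dots,N\}\setminus\{j\}$, open arcs $I_j\subset\gamma_j$, $I_j'\subset\gamma_{k(j)}$ and a compact arc $I_j''\subset I_j'$, such that:

(1) the vectors $d_j=E_j-E_{k(j)}$ form a basis of $\R^N$;

(2) if $\norm{u-e_1}_{C^1(\bar\Omega)}\le\delta_1$, then $u_1\ge3/4$, $u\cdot n\le-c_1$ on $I_j$ and $u\cdot n\ge c_1$ on $I_j'$, and every trajectory of $u$ starting on $I_j$ stays in $\Omega$ until it reaches $I_j''$.
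\end{lemma}

\begin{proof}
Let $\ell_0$ be the least distance between two components of $\p\Omega$, and let $m_j=\max_{\gamma_j}x_1$. By Sard's theorem, some horizontal line is transversal to $\p\Omega$ and meets $\gamma_j$ at a point with $x_1>m_j-\ell_0$. Let $p_j$ be the rightmost point of $\gamma_j$ on this line. To the right of $p_j$ the line enters $\Omega$. It next meets $\p\Omega$ at a point $p_j'$ of another component $\gamma_{k(j)}$. Then
\[
m_{k(j)}\ge x_1(p_j')\ge x_1(p_j)+\ell_0>m_j .
\]
If the holes are ordered by $m_j$, the matrix of the $d_j$ is triangular with unit diagonal. This proves (1).

The segment $[p_j,p_j']$ is a trajectory of $e_1$, transversal to $\p\Omega$ at both ends. Part (2) follows from continuous dependence of trajectories, with short arcs around $p_j'$ and a still shorter arc around $p_j$.
\end{proof}

\subsection{Expansion of the Vorticity Flux}

Assume in this subsection that $g$ and $r>0$ satisfy
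\begin{equation}\label{near}
\norm{u_a-e_1}_{C^1(\bar\Omega)}\le\delta_1\qquad\text{for all }a\in B_r:=\{|a|\le r\}.
\end{equation}
On $I_j$ let $s$ be arclength in the direction $\tau=n^\perp$, and let $q=-g\ge c_1$. We use the coordinate $\psi$ defined by $d\psi=q\,ds$, and a prime denotes $d/d\psi$. The slope of the flow at the wall is
\begin{equation}\label{slope}
\xi_a=\frac{u_a\cdot\tau}{q}=\xi_0+\frac{\eta_a}{q},\qquad\eta_a=\sum_ka_k\eta^k,\qquad\eta^k=\p_nh^k.
\end{equation}

\begin{theorem}\label{flux}
Let $b\in C_c^\infty(I_j)$. As $\nu\to0$, we have in $C^1(B_r)$
\[
F^\nu[b](a)=\left\{\int b\,d\psi+\nu\int\xi_ab'\,d\psi-\nu^2\int\xi_a^2b''\,d\psi\right\}d_j+O(\nu^3).
\]
\end{theorem}

\begin{proof}
All estimates are uniform in $a\in B_r$. Write $L=u_a\cdot\nabla-\nu\Delta$.

\textit{Step 1. Approximate solution.} In the tube of trajectories issuing from $I_j$, solve
\[
u_a\cdot\nabla w^0=0,\quad w^0|_{I_j}=b;\qquad u_a\cdot\nabla w^{l+1}=\Delta w^l,\quad w^{l+1}|_{I_j}=0.
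\]
Each $w^l$ is supported on the trajectories issuing from $\operatorname{supp}b$. By Lemma \ref{tubes}, its extension by zero is smooth on $B_r\times\bar\Omega$. The sum $W=\sum_{l=0}^8\nu^lw^l$ satisfies
\[
LW=-\nu^9\Delta w^8,\qquad W=b\ \text{ on }\p\Omega\setminus I_j''.
\]
Thus $R=w_a-W$ satisfies $|LR|\ls\nu^9$, is bounded on $I_j''$, and vanishes on the rest of $\p\Omega$.

\textit{Step 2. The outflow error stays at the wall.} Near $I_j'$ use as coordinates the distance $d$ to $\p\Omega$ and the arclength $s$ of the nearest boundary point. Take a smooth $\varrho(s)\ge0$ which vanishes on $I_j''$ and is positive at the endpoints of $I_j'$, and set $\Theta=d+\varrho$. On $I_j'$ we have $u_a\cdot\nabla d\le-c_1$. If $\norm{\varrho}_{C^1}$ and then $\theta_0>0$ are small enough,
\[
u_a\cdot\nabla\Theta\le-c_1/2\qquad\text{in }U=\{s\in I_j',\ \Theta<2\theta_0\},
\]
and $\varrho>2\theta_0$ at the endpoints of $I_j'$. For a small fixed $c>0$ and small $\nu$,
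\[
Le^{-c\Theta/\nu}=\frac c\nu\left(-u_a\cdot\nabla\Theta-c|\nabla\Theta|^2+\nu\Delta\Theta\right)e^{-c\Theta/\nu}\ge0\quad\text{in }U.
\]
Let $\beta=\chi(\Theta)e^{-c\Theta/\nu}$ in $U$ and $\beta=0$ elsewhere. Here $\chi\ge0$ is a cutoff equal to $1$ on $[0,\theta_0]$ and to $0$ beyond $3\theta_0/2$. The terms in $L\beta$ containing derivatives of $\chi$ are exponentially small, so $L\beta\ge-C\nu^9$. Also $\beta=1$ on $I_j''$. Lemma \ref{weight}, applied to $\pm R-C\beta$, gives $|R|\ls\beta+\nu^9$. In particular,
\begin{equation}\label{interior}
|R|\ls\nu^9\quad\text{on each fixed compact subset of }\Omega.
\end{equation}

\textit{Step 3. Reduction to the inflow arc.} Let $\chi_i$ be smooth, equal to $1$ near $\gamma_i$ and to $0$ near the other components. The field $\nu\nabla w_a-w_au_a$ is divergence free, so $h_i$ may be replaced by $\chi_i$ in \eqref{slow}. By \eqref{interior}, the contribution of $R$ is
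\[
-\int_\Omega R\,(\nu\Delta\chi_i+u_a\cdot\nabla\chi_i)=O(\nu^9).
\]
The field $\nu\nabla W-Wu_a$ has divergence $O(\nu^9)$, and on $\p\Omega$ it is supported in $I_j\cup I_j''$. Its fluxes through these two arcs are therefore opposite, up to $O(\nu^9)$. It follows that
\begin{equation}\label{C0}
\norm{F^\nu[b]-Jd_j}_{C^0(B_r)}\ls\nu^9,\qquad J(a)=\int_{I_j}(\nu\p_nW+qb)\,ds.
\end{equation}

The energy estimate for \eqref{steady} gives $\norm{w_a}_{H^1}\ls\nu^{-1}$. Differentiating \eqref{steady} in $a$ and repeating the estimate gives $\norm{\p_a^\alpha w_a}_{H^1}\ls\nu^{-1-|\alpha|}$ for $|\alpha|\le2$. Since $J$ is a polynomial in $\nu$ with smooth coefficients, $\norm{F^\nu[b]-Jd_j}_{C^2(B_r)}\ls\nu^{-3}$. Interpolation with \eqref{C0} yields
\[
\norm{F^\nu[b]-Jd_j}_{C^1(B_r)}\ls\nu^3.
\]

\textit{Step 4. Computation of $J$.} On $I_j$ we have $u_a=q(-n+\xi_a\tau)$. The equation for $w^0$ gives $\p_nw^0=\xi_a\p_sb$, and hence
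\[
\int\p_nw^0\,ds=\int\xi_ab'\,d\psi.
\]
Extend $\psi$ near $I_j$ so that it is, up to sign, a stream function of $u_a$. Then $\Delta\psi=0$, $|\nabla\psi|=|u_a|$ and $w^0=b(\psi)$. Thus $\Delta w^0=q^2(1+\xi_a^2)b''$ on $I_j$. Since $w^1=0$ there, its equation gives $\p_nw^1=-\Delta w^0/q$, and
\[
\int\p_nw^1\,ds=-\int(1+\xi_a^2)b''\,d\psi=-\int\xi_a^2b''\,d\psi.
\]
The remaining terms of $J$ are $O(\nu^3)$ in $C^1(B_r)$.
\end{proof}

\subsection{Choice of the Boundary Data}

Consider the following finite-dimensional spaces of functions on $I_j$:
\[
\mathcal L_j=\operatorname{span}\{\eta^k\}_k,\qquad\mathcal P_j=\operatorname{span}\{\eta^k\eta^l\}_{k,l}.
\]
They depend only on $\Omega$.

\begin{lemma}\label{holo}
The functions $\eta^1,\dots,\eta^N$ are linearly independent on each $I_j$. If $\sum c_{kl}\eta^k\eta^l$ vanishes on one arc $I_j$, then it vanishes on all of $\p\Omega$.
\end{lemma}

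\begin{proof}
The functions $H_k=\p_1h^k-i\p_2h^k$ are holomorphic in $\Omega$ and smooth on $\bar\Omega$. On $\p\Omega$ they equal $(n_1-in_2)\eta^k$. A holomorphic function which vanishes continuously on a smooth boundary arc is zero. Applied to $\sum c_{kl}H_kH_l$, this gives the second claim. If $\sum c_k\eta^k=0$ on $I_j$, it shows that $\sum c_kh^k$ is constant. This function vanishes on $\gamma_0$, so all $c_k$ are zero.
\end{proof}

We now choose $g$ so that the three terms in Theorem \ref{flux} can be adjusted separately.

\begin{lemma}\label{generic}
There is $g$ with zero mean, arbitrarily $C^\infty$-close to $e_1\cdot n$, such that for every $j$ the map
\[
\mathcal D:\R\times\mathcal L_j\times\mathcal P_j\to C^\infty(I_j),\qquad\mathcal D(c,\ell,P)=c-(\ell/q)'+(P/q^2)''
\]
is injective.
\end{lemma}

\begin{proof}
In terms of arclength,
\begin{equation}\label{Dq}
\mathcal D(c,\ell,P)=c-\frac{\ell_s}{q^2}+\frac{\ell q_s}{q^3}+\frac{P_{ss}}{q^4}-\frac{5P_sq_s+2Pq_{ss}}{q^5}+\frac{8Pq_s^2}{q^6}.
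\end{equation}
Choose disjoint finite sets $\Sigma_2,\Sigma_1,\Sigma_0\subset I_j$ such that evaluation on $\Sigma_2$ is an isomorphism on $\mathcal P_j$, evaluation on $\Sigma_1$ is an isomorphism on $\mathcal L_j$, and $\Sigma_0$ is a single point. For $\lambda\gg1$, take $\tilde q\in C_c^\infty(I_j)$ with zero mean and
\[
(\tilde q,\tilde q_s,\tilde q_{ss})=(0,0,\lambda^3)\text{ on }\Sigma_2,\qquad(0,\lambda,0)\text{ on }\Sigma_1,\qquad(0,0,0)\text{ on }\Sigma_0.
\]
Put $q=-e_1\cdot n+t\tilde q$. Evaluating \eqref{Dq} at the chosen points gives a square matrix. Its determinant is a polynomial in $t$, because $q$ itself does not depend on $t$ at these points.

Let $t=1$ and let $(c,\ell,P)$ be in the kernel of this matrix. The three groups of rows give
\[
\lambda^3\norm P\ls|c|+\norm\ell+\norm P,\qquad\lambda\norm\ell\ls|c|+\norm\ell+\lambda^2\norm P,\qquad|c|\ls\norm\ell+\norm P,
\]
with constants independent of $\lambda$. For large $\lambda$ the first two imply $\norm\ell+\norm P\ls|c|/\lambda$. The third then forces $(c,\ell,P)=0$. So the determinant is a nonzero polynomial, and it does not vanish for small $t>0$. We make this modification on each $I_j$, and keep $g=e_1\cdot n$ elsewhere.
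\end{proof}

Fix such a $g$, close enough to $e_1\cdot n$, and fix $r>0$ so that \eqref{near} holds. By Lemma \ref{holo} there are $s_1,\dots,s_N\in I_1$ such that
\begin{equation}\label{z}
z_i(a)=\eta_a(s_i),\qquad1\le i\le N,
\end{equation}
are linear coordinates on $\R^N$. Let $\mathcal Q_N$ be the space of vector fields on $\R^N$ whose components, in these coordinates, lie in
\[
\operatorname{span}\{1,z_1,\dots,z_N,z_1^2,\dots,z_N^2\}.
\]

\begin{theorem}\label{realize}
For every $Q\in\mathcal Q_N$ there are $b^\nu\in C_c^\infty(\bigcup_jI_j)$ such that $F^\nu[b^\nu]\to Q$ in $C^1(B_r)$ as $\nu\to0$.
\end{theorem}

\begin{proof}
Fix $j$, and let $\mathcal F$ be the linear space of functions $f(a)$ such that $F^\nu[b^\nu]\to fd_j$ in $C^1(B_r)$ for some $b^\nu\in C_c^\infty(I_j)$. The $d_j$ form a basis, so it suffices to show that $\mathcal F$ contains $1$, $z_i$ and $z_i^2$.

For $b\in C_c^\infty(I_j)$ set
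\[
T_0=\int b\,d\psi,\quad T_1(a)=\int\frac{\eta_a}q\,b'\,d\psi,\quad T_2(a)=\int\frac{\eta_a^2}{q^2}\,b''\,d\psi,\quad\kappa(b)=\int\xi_0b'\,d\psi.
\]
By \eqref{slope} and Theorem \ref{flux},
\begin{equation}\label{expand}
F^\nu[b]=\left\{T_0+\nu(\kappa(b)+T_1)-\nu^2(T_2+\text{an affine function of }a)\right\}d_j+O(\nu^3).
\end{equation}
Integration by parts gives
\[
\int\Big(cb+\frac\ell q\,b'+\frac P{q^2}\,b''\Big)d\psi=\int b\,\mathcal D(c,\ell,P)\,d\psi.
\]
Since $\mathcal D$ is injective, the left side represents every linear functional on $\R\times\mathcal L_j\times\mathcal P_j$ as $b$ varies. By Lemma \ref{holo}, the rules $\eta^k\mapsto\eta^k(s_i)$ and $\eta^k\eta^l\mapsto\eta^k(s_i)\eta^l(s_i)$ define linear functionals on $\mathcal L_j$ and $\mathcal P_j$. Hence there are $b_0,b_1,b_2\in C_c^\infty(I_j)$ for which $(T_0,T_1,T_2)$ equals
\[
(1,0,0),\qquad(0,z_i,0),\qquad(0,0,-z_i^2),
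\]
respectively.

By \eqref{expand}, the choice $b^\nu=b_0$ gives $1\in\mathcal F$, and $b^\nu=\nu^{-1}b_1$ gives $z_i+\kappa(b_1)\in\mathcal F$. So $\mathcal F$ contains all affine functions. Finally take
\[
b^\nu=\nu^{-2}b_2-\nu^{-1}\kappa(b_2)b_0 .
\]
The terms of order $\nu^{-1}$ cancel, and the limit is $z_i^2$ plus an affine function. Thus $z_i^2\in\mathcal F$.
\end{proof}

\section{Invariant Manifolds}

\subsection{Attracting Graphs}

We use twice the following case of the classical graph transform \cite{HPS}. We include the proof to fix the hypotheses.

\begin{lemma}\label{graph}
Let $E$ be a Banach space, let $\rho,M>0$, and put $\mathcal R=\R^d\times\{\zeta\in E:\norm\zeta\le\rho\}$. Let $\Phi=(A,Z):\mathcal R\to\R^d\times E$ be a map with uniformly continuous derivative, such that
\[
\norm{D_aA-I}+\norm{D_\zeta A}\le\eta,\qquad\norm{Z(a,0)}\le\eta,\qquad\norm{D_\zeta Z}\le\tfrac12,\qquad\norm{D_aZ}\le\eta+M\norm\zeta.
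\]
If $\eta$ is small in terms of $\rho$ and $M$, then $\Phi(\mathcal R)\subset\mathcal R$, and there is $\sigma\in C^1(\R^d;E)$ with $\norm\sigma_{C^1}\le C_M\eta$ whose graph is mapped onto itself. Moreover,
\begin{equation}\label{contract}
\norm{Z(a,\zeta)-\sigma(A(a,\zeta))}\le\tfrac23\norm{\zeta-\sigma(a)}\quad\text{on }\mathcal R.
\end{equation}
\end{lemma}

\begin{proof}
The inclusion follows from $\norm Z\le\eta+\rho/2$. Put $l=4(1+2M)\eta$, and let $\mathcal G$ be the set of maps $\sigma$ with $\sup\norm\sigma\le2\eta$ and $\operatorname{Lip}\sigma\le l$. For $\sigma\in\mathcal G$, the map $a\mapsto A(a,\sigma(a))$ is the identity plus a $2\eta$-Lipschitz map, hence a bijection. So $\Phi$ maps the graph of $\sigma$ onto the graph of a map $\mathcal T\sigma$. We have $\sup\norm{\mathcal T\sigma}\le2\eta$ and
\[
\operatorname{Lip}\mathcal T\sigma\le\frac{\eta+2M\eta+l/2}{1-2\eta}\le l,
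\]
so $\mathcal T\sigma\in\mathcal G$. Comparing the images of $(a,\zeta)$ and $(a,\sigma(a))$ gives
\[
\norm{Z(a,\zeta)-\mathcal T\sigma(A(a,\zeta))}\le(\tfrac12+l\eta)\norm{\zeta-\sigma(a)}.
\]
Thus $\mathcal T$ is a contraction in the uniform norm, and its fixed point satisfies \eqref{contract}.

For $\sigma\in C^1$, the derivative of $\mathcal T\sigma$ at $A(a,\sigma(a))$ is
\[
(D_aZ+D_\zeta Z\,D\sigma)(D_aA+D_\zeta A\,D\sigma)^{-1}.
\]
Regard $D\sigma$ here as an independent, uniformly continuous field of linear maps of norm at most $l$. The expression is a contraction in this field, with constant $\frac12+O(\eta)$, and depends continuously on $\sigma\in\mathcal G$. By the fibre contraction theorem \cite{HP}, the derivatives of $\mathcal T^k0$ converge uniformly. Hence the fixed point is $C^1$.
\end{proof}

In our applications, $\Phi$ is the time-$T$ map of a semiflow which is Lipschitz for $0\le t\le T$ and keeps $\{\norm\zeta\le2\eta\}$ inside $\mathcal R$ during that time. By \eqref{contract}, a point with an infinite backward $\Phi$-orbit in $\mathcal R$ lies on the graph. The semiflow carries backward orbits on the graph to backward orbits in $\mathcal R$, so it preserves the graph. By \eqref{contract} again, $\norm{\zeta(t)-\sigma(a(t))}$ decays exponentially in continuous time.

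\subsection{Quadratic Systems}

The next lemma uses the familiar device of evaluating a polynomial by fast auxiliary variables; compare \cite{V}. We write $z=(y,v)\in\R^m\times\R^{N-m}$.

\begin{lemma}\label{quad}
Let $D,X,\delta$ be as in Theorem \ref{main}. There is $N_0$ such that for every $N\ge N_0$ there exist $\mu>0$, $Q\in\mathcal Q_N$, and a compact set $\mathcal K\subset\R^N$ with nonempty interior, contained in the interior of a ball $\mathbb B$, with the following property. If $\|\tilde Q-Q\|_{C^1(\mathbb B)}\le\mu^2$, then:

(1) $\tilde Q$ is tangent to a $C^1$ graph $\Gamma=\{v=\tilde V(y),\ y\in D\}\subset\mathcal K$, and the part of $\Gamma$ over $\operatorname{int}D$ lies in $\operatorname{int}\mathcal K$. On $\Gamma$ the equation is $\dot y=\mu\tilde X(y)$, where $\tilde X$ points inward and $\|\tilde X-X\|_{C^1(D)}\le\delta$.

(2) If $|e(t)|\le\min(\mu^2,Ce^{-ct})$, the solutions of $\dot z=\tilde Q(z)+e(t)$ starting in $\mathcal K$ stay in $\mathcal K$ and converge to $\Gamma$ exponentially, uniformly in the initial point.
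\end{lemma}

\begin{proof}
Choose an inward pointing polynomial field $X_1$ with $\norm{X_1-X}_{C^1(D)}\le\delta/2$. The identity $2\alpha\beta=(\alpha+\beta)^2-\alpha^2-\beta^2$ shows that $X_1$ can be evaluated by finitely many affine operations and squarings. Thus, for some $N_0$,
\[
X_1(y)=G_0(y,V(y)),\qquad V_i(y)=G_i(y,V(y))\quad(1\le i\le N_0-m).
\]
Here the components of $G_0$ and the functions $G_i$ are affine in the coordinates and their squares. Moreover, $G_i$ involves only $y$ and $v_1,\dots,v_{i-1}$. For $i>N_0-m$ put $G_i=V_i=0$. With $G=(G_i)_{i\ge1}$, define
\[
Q=\big(\mu G_0(y,v),\ -v+G(y,v)\big)\in\mathcal Q_N.
\]

Let $\zeta=v-V(y)$, and let $\mathbb B'\subset\R^m$ be a large ball containing $D$. For $\mu=0$ the system is
\[
\dot y=0,\qquad\dot\zeta=-\zeta+G(y,V(y)+\zeta)-G(y,V(y)).
\]
The matrix $D_vG$ is strictly lower triangular. Take $\norm\zeta^2=\sum_i\vartheta^{2i}\zeta_i^2$ with $\vartheta$ small, and then $\rho$ small. We then have $\norm{D_vG}\le1/2$ for $y\in\mathbb B'$ and $\norm\zeta\le2\rho$. We also take $\rho$ so small that $G_0(y,V(y)+\zeta)$ points strictly inward for $y\in\p D$ and $\norm\zeta\le\rho$. Set
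\[
\mathcal K=\{y\in D,\ \norm\zeta\le\rho\},
\]
and let $\mathbb B$ be a ball centered at $0$ whose interior contains $\{y\in\mathbb B',\ \norm\zeta\le2\rho\}$. For small $\mu$, every field within $2\mu^2$ of $Q$ in $C^0$ points strictly inward on both parts of $\p\mathcal K$. Hence $\mathcal K$ is positively invariant in (2).

Write $\dot z=\tilde Q(z)$ in the variables $(y,\zeta)$. In its right side, replace $y$ by a smooth map $\R^m\to\mathbb B'$ which is the identity near $D$ and constant outside a compact set. For the unperturbed system with $\mu=0$, the time-$2$ map satisfies
\[
A=y,\qquad Z(y,0)=0,\qquad\norm{D_\zeta Z}\le e^{-1},\qquad\norm{D_yZ}\le M\norm\zeta.
\]
The time-$2$ map of $\tilde Q$ differs from it by $O(\mu)$ in $C^1$. Lemma \ref{graph} gives an invariant graph $\zeta=\sigma(y)$ with $\norm\sigma_{C^1}=O(\mu)$. On this graph $\tilde X=X_1+O(\mu)$ in $C^1$. This proves (1) for small $\mu$.

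In (2), let $\Delta_k=\norm{\zeta-\sigma(y)}$ at time $2k$. By \eqref{contract} and Gronwall's inequality,
\[
\Delta_{k+1}\le\tfrac23\Delta_k+C\sup_{[2k,2k+2]}|e|,
\]
and exponential decay follows.
\end{proof}

The Lorenz system involves only the products $y_1y_2$ and $y_1y_3$. The two auxiliary variables $V_1=y_1+y_2$ and $V_2=y_1+y_3$ suffice, which gives $N_0=5$.

\subsection{Navier--Stokes System}

We can now prove the two theorems of the introduction.

\begin{proof}[\bf Proof of Theorem \ref{main}]
\textit{Step 1. Choice of the data.} Take $N_0$ from Lemma \ref{quad}. Given $\Omega$ with $N\ge N_0$ holes, take $\mu,Q,\mathcal K,\mathbb B$ from that lemma, and $g,r$ from Section 3.3. The class $\mathcal Q_N$ is invariant under dilations. We identify $a$ with $(y,v)=\lambda z(a)$, where $\lambda$ is so large that $\mathbb B$ corresponds to a subset of $B_{r/2}$. Fix $a_*\in\operatorname{int}\mathcal K$ and put $u_*=u_{a_*}$.

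By Theorem \ref{realize}, applied to $Q/\mu$, there is $\nu_0\le1/16$ such that for each $\nu\le\nu_0$ some $b$ satisfies
\begin{equation}\label{close}
\norm{\mu F^\nu[b]-Q}_{C^1(\mathbb B)}\le\mu^2/2.
\end{equation}
Fix $\nu$ and $b$. Below, constants may depend on $\nu$ and $b$, unless they are denoted by $C_0$.

\textit{Step 2. Slaving of the vorticity.} Write $\omega=\eps w$ and $w=w_a+\zeta$, with $\zeta\in H^1_0(\Omega)$. Equations \eqref{vort} and \eqref{circ} become
\begin{equation}\label{fastslow}
\begin{cases}
\dot a=\eps H(a,\zeta),\\
\p_t\zeta=\nu\Delta\zeta-u_a\cdot\nabla\zeta-\eps K[w]\cdot\nabla w-\eps(D_aw_a)H(a,\zeta),
\end{cases}
\end{equation}
where
\[
H_j(a,\zeta)=\nu\int_{\p\Omega}b\,\p_nh_j-\int_\Omega w\,(u_a+\eps K[w])\cdot\nabla h_j.
\]
For $\eps=0$ we have $H(a,0)=F^\nu[b](a)$. In the right side of \eqref{fastslow}, replace $a$ by a smooth map $\R^N\to B_r$ which is the identity on $B_{r/2}$ and constant outside a compact set. The terms other than $\nu\Delta\zeta$ then form a smooth map $\R^N\times H^1_0\to\R^N\times L^2$, with derivatives bounded on bounded sets of $\zeta$.

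For $\eps=0$, the variable $a$ is constant and the equation for $\zeta$ is linear. By Lemma \ref{weight} and parabolic smoothing, its solution operator has norm at most $Ce^{-t}$ on $H^1_0$, uniformly in $a$. Choose $T$ with $Ce^{-T}\le1/4$.

Let $\rho\ge1$ be a radius independent of $\eps$, to be specified in Step 4. For small $\eps$, solutions starting in $\R^N\times\{\norm\zeta_{H^1}\le\rho\}$ stay bounded on $[0,T]$. Their time-$T$ map has bounded second derivatives, and is $O(\eps)$-close in $C^1$ to the map for $\eps=0$. Lemma \ref{graph} therefore gives an invariant graph $\zeta=\sigma(a)$ with $\norm\sigma_{C^1}\ls\eps$. For solutions starting in this set,
\begin{equation}\label{attract}
\norm{\zeta(t)-\sigma(a(t))}_{H^1}\le C_1e^{-c_2t}\norm{\zeta(0)-\sigma(a(0))}_{H^1},
\end{equation}
where $C_1,c_2>0$ do not depend on $\eps$.

\textit{Step 3. The invariant manifold.} Put $\tilde Q(a)=\mu H(a,\sigma(a))$. By \eqref{close}, $\|\tilde Q-Q\|_{C^1(\mathbb B)}\le\mu^2$ for small $\eps$. In the time $t'=\eps t/\mu$, the solutions in \eqref{attract} satisfy
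\begin{equation}\label{reduced}
\frac{da}{dt'}=\tilde Q(a)+e,\qquad|e|\le C_2\norm{\zeta-\sigma(a)}_{H^1}.
\end{equation}
Let $\tilde V$ and $\tilde X$ be given by Lemma \ref{quad}, and define
\[
\Psi(y)=u_a+\eps K[w_a+\sigma(a)],\qquad a=(y,\tilde V(y)).
\]
The cutoff has no effect on $\mathcal K$, so $S(t)\Psi(y)=\Psi(\varphi^{\eps t}(y))$. By \eqref{decomp}, $y$ is recovered from $\Psi(y)$ by a bounded linear map on $L^2$ which does not depend on $\nu$ or $\eps$. Hence $\Psi$ is a $C^1$ embedding, and part (1) holds for small $\delta_0$.

Let $\mathcal U$ be the open set defined by
\[
a\in\operatorname{int}\mathcal K,\qquad\norm{\zeta-\sigma(a)}_{H^1}<\min\{1/2,\ \mu^2/(C_1C_2)\}.
\]
It contains $\Psi(\operatorname{int}D)$. For data in $\mathcal U$, \eqref{attract} and \eqref{reduced} show that $|e|\le\mu^2$ and that $e$ decays exponentially. By Lemma \ref{quad}(2), $a(t)$ stays in $\mathcal K$ and converges exponentially to $\Gamma$. Together with \eqref{attract}, this proves part (2) on $\mathcal U$.

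\textit{Step 4. A basin independent of $\nu$.} Let $u(0)\in\mathcal V$, so that $|a(0)-a_*|\le C_0\delta_0$. Take $\eps$ so small that $\eps\norm b_{L^\infty}\le\delta_0$. The maximum principle gives $\norm{\omega(t)}_{L^\infty}\le\delta_0$, and hence $|K[\omega]|\le C_0\delta_0\le1/4$ for small $\delta_0$. As long as $a(t)\in\mathcal K$ we thus have $u_1\ge1/2$, and Lemma \ref{weight} gives
\begin{equation}\label{flush}
\norm{\omega(t)}_{L^\infty}\le C_0\delta_0e^{-t}+\eps\norm b_{L^\infty}.
\end{equation}
Inserting this in \eqref{circ}, we obtain
\begin{equation}\label{drift}
|a(t)-a_*|\le C_0\delta_0+C\eps t.
\end{equation}
Fix $\delta_0$, independently of $\nu$, so that the closed ball of radius $2C_0\delta_0$ about $a_*$ lies in $\operatorname{int}\mathcal K$. For small $\eps$, a continuity argument shows that \eqref{flush} and \eqref{drift} hold, with $a(t)\in\operatorname{int}\mathcal K$, for $0\le t\le2|\log\eps|$.

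At $t_1=|\log\eps|$, \eqref{flush} gives $\norm w_{L^\infty}\le C$. Parabolic smoothing then gives $\norm{\zeta(t_1+1)}_{H^1}\le\rho$ for some $\rho\ge1$ independent of $\eps$. This is the radius used in Step 2. By \eqref{attract}, the solution enters $\mathcal U$ after a further time which is bounded independently of $\eps$. For small $\eps$ this happens before $2|\log\eps|$. Smoothing also bounds $S(t)\mathcal V$ in $H^2$ for $1\le t\le2|\log\eps|$. Part (2) on $\mathcal V$ now follows from Step 3.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{strange}]
Take a smooth flow on a closed manifold which has the suspended solenoid \cite{S} as a hyperbolic attractor $\Lambda$. Embed the manifold in some $\R^m$, and extend the vector field to a tubular neighborhood with a strong contraction in the normal directions. Call the extension $X$. Then $\Lambda$ is a hyperbolic attractor of $X$. A regular sublevel set of a smooth Lyapunov function gives a compact domain $D$, with $X$ strictly inward on $\p D$, whose maximal invariant set is $\Lambda$.

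We use the structural stability of locally maximal hyperbolic sets \cite{FH}. It provides $\delta>0$ such that, for $\|\tilde X-X\|_{C^1(D)}\le\delta$, the maximal invariant set $\tilde\Lambda\subset\operatorname{int}D$ of $\tilde X$ is hyperbolic and orbit equivalent to $\Lambda$ by a homeomorphism close to the identity. Apply Theorem \ref{main} with this $\delta$, and set $N_1=N_0$ and $\mathcal A=\Psi(\tilde\Lambda)$. Part (2) follows, and so does the bound on the diameter. Transitivity, density of periodic orbits and positivity of the entropy are preserved by orbit equivalence of flows without rest points.

For part (1), let $u_k\in\mathcal U\cup\mathcal V$ and $t_k\to\infty$. By Theorem \ref{main}(2) and the compactness of $\Psi(D)$, we may pass to a subsequence along which $S(t_k-l)u_k$ converges to a point of $\Psi(D)$ for every integer $l\ge0$. These limits form a backward orbit in $\Psi(D)$, so they belong to $\mathcal A$. Hence $\mathcal A$ attracts $\mathcal U\cup\mathcal V$ uniformly. Since $\mathcal U$ is a neighborhood of $\mathcal A$, the proof is complete.
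\end{proof}

\begin{thebibliography}{99}

\bibitem{BBP}
Bedrossian, J.; Blumenthal, A.; Punshon-Smith, S.
Lagrangian chaos and scalar advection in stochastic fluid mechanics.
\emph{J. Eur. Math. Soc.} \textbf{24} (2022), 1893--1990.

\bibitem{BBLV}
van den Berg, J. B.; Breden, M.; Lessard, J.-P.; van Veen, L.
Spontaneous periodic orbits in the Navier--Stokes flow.
\emph{J. Nonlinear Sci.} \textbf{31} (2021), Paper No. 41.

\bibitem{FH}
Fisher, T.; Hasselblatt, B.
\emph{Hyperbolic Flows.} EMS, 2019.

\bibitem{GW}
Guo, Y.; Wang, Y.
Stability of inflow problem for hyperbolic systems.
arXiv:2604.17334.

\bibitem{H}
Henry, D.
\emph{Geometric Theory of Semilinear Parabolic Equations.}
Lecture Notes in Math. 840, Springer, 1981.

\bibitem{HP}
Hirsch, M. W.; Pugh, C. C.
Stable manifolds and hyperbolic sets.
\emph{Proc. Sympos. Pure Math.} \textbf{14} (1970), 133--163.

\bibitem{HPS}
Hirsch, M. W.; Pugh, C. C.; Shub, M.
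\emph{Invariant Manifolds.}
Lecture Notes in Math. 583, Springer, 1977.

\bibitem{L}
Lions, J.-L.
\emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires.} Dunod, 1969.

\bibitem{Lo}
Lorenz, E. N.
Deterministic nonperiodic flow.
\emph{J. Atmospheric Sci.} \textbf{20} (1963), 130--141.

\bibitem{MY}
Morgulis, A.; Yudovich, V.
Arnold's method for asymptotic stability of steady inviscid incompressible flow through a fixed domain with permeable boundary.
\emph{Chaos} \textbf{12} (2002), 356--371.

\bibitem{O}
OpenAI.
Universal computation with eventually stationary Navier--Stokes forcing.
Preprint, 2026, github.com/openai/math.

\bibitem{P}
Pol\'a\v cik, P.
High-dimensional $\omega$-limit sets and chaos in scalar parabolic equations.
\emph{J. Differential Equations} \textbf{119} (1995), 24--53.

\bibitem{RT}
Ruelle, D.; Takens, F.
On the nature of turbulence.
\emph{Comm. Math. Phys.} \textbf{20} (1971), 167--192.

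\bibitem{S}
Smale, S.
Differentiable dynamical systems.
\emph{Bull. Amer. Math. Soc.} \textbf{73} (1967), 747--817.

\bibitem{Ta}
Tao, T.
On the universality of the incompressible Euler equation on compact manifolds.
\emph{Discrete Contin. Dyn. Syst.} \textbf{38} (2018), 1553--1565.

\bibitem{T}
Temam, R.
\emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics.}
Second edition, Springer, 1997.

\bibitem{TL}
Torres de Lizaur, F.
Chaos in the incompressible Euler equation on manifolds of high dimension.
\emph{Invent. Math.} \textbf{228} (2022), 687--715.

\bibitem{V}
Vakulenko, S.
Strange attractors for Oberbeck--Boussinesq model.
\emph{J. Dynam. Differential Equations} \textbf{33} (2021), 303--343.

\bibitem{WZ}
Wilczak, D.; Zgliczy\'nski, P.
A geometric method for infinite-dimensional chaos: symbolic dynamics for the Kuramoto--Sivashinsky PDE on the line.
\emph{J. Differential Equations} \textbf{269} (2020), 8509--8548.

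\bibitem{Y64}
Yudovich, V. I.
A two-dimensional non-stationary problem on the flow of an ideal incompressible fluid through a given region.
\emph{Mat. Sb. (N.S.)} \textbf{64} (106) (1964), 562--588.

\bibitem{Y03}
Yudovich, V. I.
Eleven great problems of mathematical hydrodynamics.
\emph{Mosc. Math. J.} \textbf{3} (2003), 711--737.

\end{thebibliography}
\end{document}
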